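\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}

\begin{document}

\title{A Constant-Factor Approximation for the Santa Claus Problem\\ with Submodular and XOS Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Santa Claus problem, $n$ items must be divided among $m$ children so as to maximize the value of the worst-off child; each item has an intrinsic value and is wanted by only some of the children. Haeupler, Saha and Srinivasan gave the first constant-factor approximation algorithm for additive valuations. For submodular valuations the best known ratio has been $O(\log\log n)$, due to Bamas, Garg and Rohwedder.

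We show that a constant factor can be achieved for all submodular valuations, and even for all fractionally subadditive (XOS) valuations. Our algorithm is deterministic, has ratio $14+\eps$, and needs only value queries in the submodular case. It is an ascending auction that, for each guess of the optimum, ends after $O(n/\eps)$ executed bids. The same auction shows that the configuration LP has integrality gap at most $12$ for XOS valuations, and finds $(12+\eps)$-relaxed perfect matchings in regular non-uniform hypergraphs.

For arbitrary subadditive valuations, we bound the integrality gap by $O((\log\log n)^2)$ and estimate the optimum within this factor using polynomially many value and demand queries. Whether a constant is possible in this last setting remains open.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Max-min allocation is a basic model of fair division: $n$ indivisible items are handed out to $m$ children, and the value received by the worst-off child should be as large as possible. Its best-studied case is the Santa Claus problem of Bansal and Sviridenko \cite{BS}, in which values are additive and item $j$ is worth either $p_j$ or nothing to each child. Feige \cite{Feige08} used the Lov\'asz Local Lemma (LLL) to prove that the configuration LP for this problem has a constant integrality gap. Haeupler, Saha and Srinivasan (HSS) \cite[Section 4]{HSS} turned his proof into the first constant-factor approximation algorithm, as the leading application of their method for LLL instances with super-polynomially many events. Work based on hypergraph matchings \cite{AFS,AKS} has since brought the ratio down to $4+\eps$ \cite{CM,DRZ} and the gap down to $3.4$ \cite{HS,BH}, while any ratio below $2$ is NP-hard \cite{BD}. All of these algorithms and gap bounds depend on additivity. We remove this assumption from the theorem of HSS.

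Throughout, $\log$ is the logarithm to the base $2$, and $w(S)=\sum_{j\in S}w_j$ for a vector $w$ and a set $S$.

Let child $i$ have a valuation $f_i$ on sets of items. We call an instance \emph{restricted} if there are numbers $p_j$ such that $f_i(\{j\})\in\{0,p_j\}$ for all $i$ and $j$. For additive $f_i$ this is exactly the problem treated by HSS. It also contains the model of Bamas, Garg and Rohwedder (BGR) \cite{BGR}, where $f_i(S)=f(S\cap\Gamma_i)$ for a common submodular function $f$ and wish lists $\Gamma_i$. BGR gave a randomized $O(\log\log n)$-approximation for their model, which has remained the best bound (see \cite{Boehmer,CFHLZ}). Constant factors were known in special cases, such as identical valuations \cite{Boehmer}. As BGR explain, each of the two known routes to a constant meets an obstacle:
\begin{description}
\item[(a)] the LLL route shrinks all bundles together by sampling the items, but bundles of equal value can now have very different sizes, so that no single sampling rate suits them all; and
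\item[(b)] the local-search route charges one bundle to another of the same volume, but an item can now carry a different weight in each bundle that contains it.
\end{description}

We avoid both by putting prices on the items. A child who needs a bundle takes a cheap one worth two to three times what it needs, even if other children hold some of the items, and raises the prices of these items. The extra value is a cushion: the child asks for a new bundle only after later bidders have used it up. Prices never fall, so the danger is that abandoned bundles drive them up indefinitely. Our main observation is that the bidders who use up a cushion can be charged for the entire abandoned bundle. The total price increase is then at most the total ``stake'' of the children who currently hold bundles. The configuration LP in turn bounds this stake by a fixed fraction of the total price. Hence the total price stays $O(n)$, and the auction must stop. Theorem~\ref{thm:auction} states this in a form that covers all of our applications.

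Several ingredients come from earlier work. Ascending auctions for matchings are classical \cite{DGS}, and pricing items by a supporting additive function is the basis of the XOS welfare algorithm of Dobzinski, Nisan and Schapira \cite{DNS}. Charging evicted objects to evictors that are heavier by a constant factor is familiar from streaming matching \cite{FKMSZ} and from online allocation with cancellations \cite{BHK}. We treat the big items as a matroid on the children, following Davies, Rothvoss and Zhang \cite{DRZ}. As in Annamalai, Kalaitzis and Svensson \cite{AKS}, the configuration LP appears only in the analysis.

The applications are of two kinds.

\subsection{Applications with a constant factor}

\noindent
\emph{Submodular and XOS Valuations:}
We give a deterministic polynomial-time $(14+\eps)$-approximation for restricted instances with monotone submodular valuations, using value queries. The same ratio holds for XOS valuations with their standard oracles. It improves to $12+\eps$ when the XOS functions are listed explicitly, and the integrality gap of the configuration LP is at most $12$ (Theorem~\ref{thm:main}). For additive valuations these constants do not compete with $4+\eps$; the gain is that the constant-factor theorem now holds for a far larger class. Some restriction on the instance is necessary: for unrestricted XOS valuations, polynomially many queries cannot give a ratio $o(\sqrt{m/\log m})$ \cite{CFHLZ}.

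\smallskip \noindent
\emph{Relaxed Matchings in Hypergraphs:}
The combinatorial core of \cite{BGR} is that a regular weighted hypergraph, whose edges may have arbitrary sizes, has an $O(\log\log n)$-relaxed perfect matching. We replace $O(\log\log n)$ by $12+\eps$ (Section~\ref{sec:hyper}).

\subsection{An application to subadditive valuations}

One would like a constant factor for all subadditive valuations. Here we obtain less. By letting $O(\log\log n)$ children share an item during the auction, we prove that the integrality gap is $O((\log\log n)^2)$ on restricted instances, and that the optimum can be estimated within this factor in polynomial time (Section~\ref{sec:beyond}). The last step of the proof, which removes the sharing, is not known to be efficient. So this result, like Feige's for the additive case, estimates the optimum without constructing the allocation.

\subsection{Preliminaries \& Algorithmic Framework}

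Let $\C$ be the set of items. Every valuation $f$ in this paper is monotone, has $f(\emptyset)=0$, and is \emph{subadditive}: $f(X\cup Y)\le f(X)+f(Y)$. It is \emph{XOS} if it is the maximum of finitely many nonnegative additive functions, called its \emph{clauses}. It is \emph{submodular} if the marginal value $f(X\cup\{j\})-f(X)$ does not increase as $X$ grows. Submodular valuations are XOS.

We use three standard types of query. A \emph{value query} returns $f(S)$. A \emph{demand query} at prices $q\ge0$ returns a set $S$ maximizing $f(S)-q(S)$; it can be confined to any subset of the items by pricing the others above $f(\C)$. For XOS valuations, a \emph{clause query} at $S$ returns a clause $w$ with $w(S)=f(S)$. Running times are allowed to depend polynomially on the bit length of the answers.

Our algorithms guess the value that each child is to receive and scale it to $1$. After this, they need only the following property.

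\begin{definition}
\textbf{(Separated instance)}
An instance is \emph{separated} if the items are split into a set $\Sm$ of \emph{small} items and a set $\C\setminus\Sm$ of \emph{big} items such that, for every child $i$,
\[
f_i(\{j\})\le 1 \ \text{ if $j$ is small},\qquad f_i(\{j\})\in\{0\}\cup[1,\infty)\ \text{ if $j$ is big}.
\]
\end{definition}

If all valuations of a restricted instance are divided by any $\lambda>0$, the result is separated, with $\Sm=\{j:p_j\le\lambda\}$. Call a set of children \emph{matchable} if its members can be given distinct big items that they value positively. The matchable sets are the independent sets of a transversal matroid $\M$, and independence is tested by bipartite matching.

\subsection{Review of the Configuration LP}

A \emph{configuration} of child $i$ for the target $T$ is a set $C$ with $f_i(C)\ge T$. The configuration LP \cite{BS}, which we denote by $\LP(T)$, has a variable $x_{i,C}\ge0$ for each such pair and the constraints
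\[
\forall i:\ \sum_C x_{i,C}=1,\qquad\qquad \forall j:\ \sum_i\sum_{C\ni j}x_{i,C}\le1 .
\]
Let $T^*$ be the largest feasible target. Then $\OPT\le T^*$, and $T^*/\OPT$ is the integrality gap.

For a separated instance and prices $\pi\ge0$ on the small items, define
\[
c_i(\pi)=\min\{\pi(C): C\subseteq\Sm,\ f_i(C)\ge T\},
\]
with $c_i(\pi)=\infty$ if $f_i(\Sm)<T$. Note that $c_i(\pi)$ cannot decrease when prices rise. The next lemma, a form of weak duality, is the only fact about the LP that the analysis of the auction uses.

\begin{lemma}
\label{lem:lp}
Suppose that $\LP(T)$ is feasible for a separated instance. Let $y_1,\ldots,y_m$ be reals with $0\le y_i\le c_i(\pi)$, and let $I$ be a basis of $\M$ of maximum $y$-weight. Then $\sum_{i\notin I}y_i\le\pi(\Sm)$.
\end{lemma}

\begin{proof}
Fix a solution $x$. Call a pair $(i,C)$ big if $C$ contains a big item that $i$ values positively, and choose one such item for each big pair. Let $z_i$ be the total $x$-weight of the big pairs of $i$. The chosen items define a fractional matching between children and big items in which child $i$ has degree $z_i$. The bipartite matching polytope is integral, so $\sum_i y_iz_i\le y(I)$.

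For every other pair, subadditivity gives $f_i(C\cap\Sm)\ge T$, and hence $\pi(C\cap\Sm)\ge y_i$. Therefore
\[
\sum_i y_i(1-z_i)\le\sum_{i,C}x_{i,C}\,\pi(C\cap\Sm)\le\pi(\Sm).
\]
Adding the two inequalities proves the lemma.
\end{proof}

\section{The Auction}
\label{sec:auction}

Fix a separated instance, a target $T$, a value $v\ge1$ and a number $\theta\in(0,1)$, and set
\[
\Lambda=\frac{n}{1-\theta}.
\]
The auction has $d$ \emph{tiers} $0,\ldots,d-1$, and tier $t$ comes with a number $\kappa_t\ge1$. Each small item has one \emph{slot} in each tier, but only one price. Until Section~\ref{sec:beyond} we will have $d=v=1$, and a slot is then simply an item.

\begin{definition}
\label{def:bid}
\textbf{(Bid)}
A \emph{bid} of child $i$ at prices $\pi$ consists of a tier $t$, a nonempty set $B\subseteq\Sm$, \emph{amounts} $b_j\ge\pi_j$ for $j\in B$, and a \emph{cushion} $h>0$, such that:
\begin{description}
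\item[(B1)] $f_i(B\setminus X)\ge v$ for every $X\subseteq B$ with $b(X)<h$;
\item[(B2)] $b(B)\ge2\pi(B)$;
\item[(B3)] $\bigl(b(B)-\pi(B)\bigr)+\kappa_t\,\pi(B)\le\kappa_t h$.
\end{description}
The \emph{stake} of the bid is $\kappa_th$.
\end{definition}

Condition (B1) says that the child is content as long as its losses stay below the cushion. In (B3), the stake pays for two things: the rise in prices, and the damage to the previous holders.

\begin{definition}
\textbf{(Bidding rule)}
A \emph{bidding rule} is a deterministic procedure with the following guarantee. Given a child $i$ with $f_i(\Sm)\ge T$, and prices with $\pi_j\ge1$ for all $j\in\Sm$ and $\pi(\Sm)\le\Lambda$, it returns a bid of $i$ with stake at most $\theta\, c_i(\pi)$.
\end{definition}

The auction maintains prices $\pi$, a \emph{quote} $y_i$ for each child, and a basis $I$ of $\M$, whose members will receive big items. Some children outside $I$ are \emph{served}. A served child has a current bid and holds some of the slots that it bid for.

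Initially all prices are $1$ and no child is served. We set $y_i=0$ if $f_i(\Sm)\ge T$ and $y_i=\Lambda$ otherwise, and let $I$ be a basis of maximum $y$-weight. While some child $i\notin I$ is not served, we do the following.
\begin{enumerate}
\item If $\pi(\Sm)>\Lambda$ or $f_i(\Sm)<T$, stop and report failure.
\item Obtain a bid $(t,B,b,h)$ of $i$ from the bidding rule, and replace $y_i$ by $\max\{y_i,\kappa_th\}$.
\item If some basis of the form $I+i-i'$ is heavier than $I$, replace $I$ by the heaviest such basis and discard the bid.
\item Otherwise \emph{execute} the bid. Child $i$ becomes served and takes the tier-$t$ slots of all items in $B$ from their holders, and $\pi_j$ is set to $b_j$ for $j\in B$. Then consider each other served child. If its own amounts on the slots it has lost since its current bid add up to at least its cushion, it ceases to be served and releases its remaining slots. No price is lowered.
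\end{enumerate}

\begin{theorem}
\label{thm:auction}
With any bidding rule, the auction stops after at most $(m+1)(\Lambda+1)$ iterations, at most $\Lambda$ of which execute a bid. Furthermore:
\begin{enumerate}
\item if it does not fail, it yields a matchable set $I$ and sets $A_i\subseteq\Sm$ for $i\notin I$, such that $f_i(A_i)\ge v$ and every item lies in at most $d$ of the sets $A_i$;
\item if $\LP(T)$ is feasible, it does not fail.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose a served child has the current bid $(t,B,b,h)$ and has lost the slots of $X\subseteq B$. Define its \emph{credit} to be $\kappa_t(h-b(X))$. This is positive and at most its stake, hence at most its quote. All other children have credit $0$. Let $\Phi$ be the total credit. We show that three invariants hold between iterations.

\smallskip\noindent
\emph{(I1) We have $y_i\le\theta\,c_i(\pi)$ for all $i$.} This is true initially. Step~2 preserves it by the guarantee of the bidding rule, and Step~4 preserves it because prices only rise.

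\smallskip\noindent
\emph{(I2) The basis $I$ has maximum weight and contains no served child.} Only unserved children enter $I$, and only children outside $I$ become served. For the weight, consider the moment after Step~2. Only the quote of $i\notin I$ has changed, so no basis avoiding $i$ is heavier than $I$. If $J$ is a basis containing $i$, the symmetric exchange property gives an $i'\in I\setminus J$ such that $I+i-i'$ and $J-i+i'$ are both bases. From $y(J-i+i')\le y(I)$ we get $y(J)\le y(I+i-i')$. Thus $I$ has maximum weight after Step~3.

\smallskip\noindent
\emph{(I3) We have $\Phi\ge\pi(\Sm)-n$.} This is true initially, and only Step~4 changes either side. Consider the execution of a bid $(t,B,b,h)$ at prices $\pi$. The right side grows by $b(B)-\pi(B)$, and the credit of the bidder grows from $0$ to $\kappa_th$. The tier-$t$ slot of an item $j\in B$ has at most one previous holder. That holder's amount on $j$ was once the price of $j$, so it is at most $\pi_j$. The other children therefore lose at most $\kappa_t\pi(B)$ credit in total. This includes the children who cease to be served, since their credit becomes $0$ when the formula would make it at most $0$. By (B3), $\Phi$ grows by at least $b(B)-\pi(B)$.

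\smallskip
We next count iterations. A bid is executed only when $\pi(\Sm)\le\Lambda$, and by (B2) it raises $\pi(\Sm)$ by at least $\pi(B)\ge1$. Since $\pi(\Sm)$ starts at $|\Sm|$, at most $\Lambda$ bids are executed. By (I2), an exchange in Step~3 happens only if Step~2 has just raised a quote. While the prices are unchanged, each quote is raised at most once, because the rule is deterministic. So there are at most $m$ consecutive exchanges, and the bound on the number of iterations follows.

For part (1), let $A_i$ be the set of items whose slots $i$ holds at the end, and apply (B1). For part (2), invariants (I1) and (I2) allow us to apply Lemma~\ref{lem:lp} to the numbers $y_i/\theta$. Together with (I3), this gives
\[
\pi(\Sm)-n\ \le\ \Phi\ \le\ \sum_{i\notin I}y_i\ \le\ \theta\,\pi(\Sm)
\]
at the start of every iteration. Hence $\pi(\Sm)\le\Lambda$. Also $\sum_{i\notin I}y_i\le\theta\Lambda<\Lambda$, so every child with $f_i(\Sm)<T$ lies in $I$. Neither test in Step~1 can cause a failure.
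\end{proof}

\paragraph{Remarks}
\begin{itemize}
\item The proof never compares the sizes of two bundles, and it compares their weights only through the price of a common item. This is why obstacles (a) and (b) do not arise.
\item The auction can be run with any matroid $\M$ on the children that is given by an independence oracle. Suppose that the children outside some independent set have disjoint configurations of small items. Then Lemma~\ref{lem:lp} holds with the same proof, taking $z$ to be the indicator vector of that set, and the auction does not fail. Thus our results also apply in the matroid setting of \cite{DRZ}.
\end{itemize}

\section{A Constant-Factor Approximation Algorithm for Submodular and XOS Valuations}
\label{sec:santa}

In this section we take $d=v=1$ and $\kappa_0=3$. A successful auction then gives every child value at least $1$: the children in $I$ receive big items, and the others receive the disjoint sets $A_i$. It remains to supply bidding rules. We first reduce this task to finding a cheap set with suitable additive weights, and then find such sets for each type of oracle.

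\subsection{From additive weights to a bid}

\begin{definition}
\label{def:offer}
\textbf{(Offer)}
A \emph{$\rho$-offer} for child $i$ at prices $\pi$ is a set $B\subseteq\Sm$ with nonnegative weights $w$ such that:
\begin{enumerate}
\item $f_i(X)\ge w(X)$ for all $X\subseteq B$;
\item $2\le w(B)\le3$;
\item $\pi(B)\le\rho\,w(B)$, and $\pi_j\le2\rho\,w_j$ for all $j\in B$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:offer}
A $\rho$-offer with $\rho>0$ yields a bid with stake $12\rho$.
\end{lemma}

\begin{proof}
Let $\mu=w(B)$, and set $h=4\rho$ and $b_j=4\rho w_j/(\mu-1)$. The stake is $3h=12\rho$. Since $\mu\le3$ we have $b_j\ge2\rho w_j$, which gives both $b_j\ge\pi_j$ and (B2). If $b(X)<h$ then $w(X)<\mu-1$, so $f_i(B\setminus X)\ge w(B\setminus X)>1$; this is (B1). Finally, (B3) holds because
\[
b(B)+2\pi(B)\ \le\ \frac{4\rho\mu}{\mu-1}+2\rho\mu\ =\ 12\rho+\frac{2\rho(\mu-2)(\mu-3)}{\mu-1}\ \le\ 12\rho .
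\qedhere
\]
\end{proof}

\subsection{Finding offers}

In the next three lemmas, $T\ge4$, child $i$ has $f_i(\Sm)\ge T$, and the prices satisfy $\pi_j\ge1$ and $\pi(\Sm)\le\Lambda$. We write $f=f_i$ and $c=c_i(\pi)$, so that $c\le\Lambda$.

\begin{lemma}
\label{lem:submodular}
If $f$ is submodular, a $\rho$-offer with $\rho\le c/(T-2)$ can be found with $O(n^2)$ value queries.
\end{lemma}

\begin{proof}
Start with $B=\emptyset$. While $f(B)<2$, add the small item $j$ with the largest ratio of marginal value to price, and let $w_j$ be this marginal value. It is positive because $f(\Sm)>2$, and at most $1$ because $j$ is small. So we end with $2\le w(B)=f(B)<3$. By submodularity, $f(X)\ge w(X)$ for all $X\subseteq B$, and the ratios $\pi_j/w_j$ do not decrease along the process. Let $\rho$ be the last of these ratios. Then $\pi_j\le\rho w_j$ for all $j\in B$, so we have a $\rho$-offer.

Let $B'$ be the set before the last step. Every small item $j$ has marginal value at most $\pi_j/\rho$ with respect to $B'$. Hence, for every configuration $C\subseteq\Sm$,
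\[
T-2\ \le\ f(B'\cup C)-f(B')\ \le\ \pi(C)/\rho .
\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:xos}
If $f$ is XOS and $0<\delta\le1$, a $\rho$-offer with $\rho\le(1+\delta)c/(T-2)$ can be found with $O(\delta^{-1}\log\Lambda)$ demand and value queries and one clause query.
\end{lemma}

\begin{proof}
Let $D_\rho\subseteq\Sm$ be the answer to a demand query at prices $\pi/\rho$. If $f(D_\rho)<2$, then comparing $D_\rho$ with a cheapest configuration gives $T-c/\rho<2$, that is, $\rho<c/(T-2)$. Also $D_{1/2}=\emptyset$, since $f(S)\le|S|\le\pi(S)$ for all $S\subseteq\Sm$. Starting from $\rho=1/2$, multiply $\rho$ by $1+\delta$ until $f(D_\rho)\ge2$. This takes $O(\delta^{-1}\log\Lambda)$ steps, and ends with $\rho\le(1+\delta)c/(T-2)$.

Let $w$ be a clause with $w(D_\rho)=f(D_\rho)$. For $j\in D_\rho$, the optimality of $D_\rho$ gives
\[
\pi_j/\rho\ \le\ f(D_\rho)-f(D_\rho\setminus\{j\})\ \le\ w_j\ \le\ f(\{j\})\ \le\ 1 .
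\]
So any minimal subset of $D_\rho$ of weight at least $2$ is a $\rho$-offer.
\end{proof}

\begin{lemma}
\label{lem:explicit}
If $f$ is given by a list of clauses, a $\rho$-offer with $\rho\le c/T$ can be found in time polynomial in the length of the list and of the prices.
\end{lemma}

\begin{proof}
For each clause $w$ with $w(\Sm)\ge T$, solve the fractional knapsack problem
\[
q(w)=\min\Bigl\{\sum_{j\in\Sm}\pi_jz_j:\ \sum_{j\in\Sm}w_jz_j=T,\ \ z\in[0,1]^{\Sm}\Bigr\}
\]
by taking the items of positive weight in increasing order of $\pi_j/w_j$. Choose the clause with the smallest $q(w)$, and put $\rho=q(w)/T$. A cheapest configuration has weight at least $T$ in some clause, so $q(w)\le c$.

Let $B$ be the shortest prefix of the order with $w(B)\ge2$; then $w(B)<3$. A prefix has at most the average ratio of the knapsack solution, so $\pi(B)\le\rho\,w(B)$. From the last item of $B$ onwards, the solution has weight at least $T-2$. Hence each $j\in B$ satisfies $\pi_j/w_j\le q(w)/(T-2)\le2\rho$.
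\end{proof}

\subsection{Putting the pieces together}

\begin{lemma}
\label{lem:separated}
Let $0<\eps\le1$, and consider a separated instance. Let $T=14+\eps$ if the valuations are submodular with value queries, or XOS with value, demand and clause queries. Let $T=12+\eps$ if they are given by lists of clauses. A deterministic algorithm, polynomial in the input size and $1/\eps$, either gives every child value at least $1$ or correctly reports that $\LP(T)$ is infeasible.
\end{lemma}

\begin{proof}
Take $\theta=(12+\eps/2)/(12+\eps)$, so that $\Lambda\le26n/\eps$. Lemma~\ref{lem:submodular}, Lemma~\ref{lem:xos} with $\delta=\eps/24$, or Lemma~\ref{lem:explicit} gives a $\rho$-offer with $12\rho\le\theta\,c_i(\pi)$. By Lemma~\ref{lem:offer} this is a bidding rule, and Theorem~\ref{thm:auction} applies.

All numbers have polynomial bit length. Indeed, the prices never exceed $2\Lambda$, and each of the at most $\Lambda$ executed bids multiplies their common denominator by an integer of polynomial length.
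\end{proof}

We can now prove our main theorem.

\begin{theorem}
\label{thm:main}
Let $0<\eps\le1$. There is a deterministic algorithm for restricted instances, polynomial in the input size and $1/\eps$, that gives every child value at least
\begin{itemize}
\item $T^*/(14+\eps)$, if the valuations are submodular and given by value queries;
\item $T^*/(14+\eps)$, if they are XOS and given by value, demand and clause queries;
\item $T^*/(12+\eps)$, if they are XOS and given by lists of clauses.
\end{itemize}
Here $T^*\ge\OPT$. In particular, the configuration LP has integrality gap at most $12$ on restricted instances with XOS valuations.
\end{theorem}

\begin{proof}
Let $\beta$ be the largest number such that all children can be matched to distinct items worth at least $\beta$ to them, with $\beta=0$ if $n<m$. It can be computed by bipartite matching, and we claim that
\begin{equation}
\label{eqn:range}
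\beta\le T^*\le n\beta .
\end{equation}
The first inequality is clear. If $T^*>0$, then by subadditivity every configuration for $T^*$ contains an item worth at least $T^*/n$ to its child. Choosing one such item in each turns a solution of $\LP(T^*)$ into a fractional matching that covers all children. So an integral one exists, which proves (\ref{eqn:range}). In particular we may assume $\beta>0$.

Let $T$ be the target of Lemma~\ref{lem:separated} with $\eps/2$ in place of $\eps$. For each $\tau=\beta(1+\eps/30)^k\le n\beta$, $k=0,1,\ldots$, divide all valuations by $\tau/T$ and run the algorithm of that lemma. Return the best allocation found. By (\ref{eqn:range}), some $\tau$ satisfies $T^*/(1+\eps/30)\le\tau\le T^*$. For this $\tau$ the scaled instance has $\LP(T)$ feasible, so every child receives original value at least $\tau/T$. Since $T\le15$, we have $T(1+\eps/30)\le T+\eps/2$, and the three guarantees follow.

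Every XOS valuation has a finite list of clauses. So the third guarantee, with $\eps\to0$, gives $\OPT\ge T^*/12$.
\end{proof}

\section{Relaxed Matchings in Non-uniform Hypergraphs}
\label{sec:hyper}

The algorithms of \cite{BS,HSS} work by reduction to a matching problem in a regular uniform hypergraph. BGR \cite{BGR} introduced the following weighted and non-uniform version. The vertices are players and $n$ resources. Each hyperedge $C$ consists of one player and some resources, and gives these resources weights $w_{j,C}\ge0$ with sum $W_C>0$. An \emph{$\alpha$-relaxed perfect matching} chooses for each player one of its hyperedges $C$, and a set of resources of $C$ of weight at least $W_C/\alpha$, such that the chosen sets are disjoint.

BGR showed that if all vertices have the same degree and $w_{j,C}\le W_C/\alpha$ for all $j$ and $C$, then such a matching can be found in randomized polynomial time for some $\alpha=O(\log\log n)$. A constant suffices.

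\begin{theorem}
\label{thm:hyper}
Let $\alpha=12+\eps$ with $0<\eps\le1$, and let $\ell\ge1$. Suppose that every player lies in at least $\ell$ hyperedges, every resource lies in at most $\ell$ hyperedges, and $w_{j,C}\le W_C/\alpha$ for all $j$ and $C$. Then an $\alpha$-relaxed perfect matching can be found deterministically in time polynomial in the input size and $1/\eps$.
\end{theorem}

\begin{proof}
Regard the players as children and the resources as items. Give child $i$ one clause for each of its hyperedges $C$, with weight $\alpha w_{j,C}/W_C$ on each resource $j$ of $C$ and weight $0$ elsewhere. No item is worth more than $1$ to any child, so the instance is separated with all items small. If each child puts equal LP weight on each of its hyperedges, we get a solution of $\LP(\alpha)$. Lemma~\ref{lem:separated} therefore finds disjoint sets of value at least $1$. For each child, a clause attaining the value of its set identifies the required hyperedge.
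\end{proof}

\section{Beyond XOS Valuations}
\label{sec:beyond}

A subadditive valuation need not provide the weights of Definition~\ref{def:offer}: a set may lose most of its value when a tiny fraction of its price is removed. We will show that one can always find a set that is either robust against such losses or correspondingly cheap. A child with a cheap and fragile set can afford to raise prices by a large factor. It can then be evicted safely only by bidders who use an equally large factor, and this is the purpose of the tiers. The idea of searching over doubly exponential scales comes from the subadditive prophet inequality of D\"utting, Kesselheim and Lucier \cite{DKL}.

Assume $n\ge4$, and let $d$ be the smallest number in $\{1,2,4,\ldots\}$ with $d\ge\log\log n$. We use the parameters
\begin{equation}
\label{eqn:params}
v=2d,\qquad T=(d+96)v,\qquad \theta=\tfrac12,\qquad \eta_t=2^{-2^t},\qquad \kappa_t=2/\eta_t .
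\end{equation}
Note that $\Lambda=2n$, $\eta_0=1/2$, $\eta_{t+1}=\eta_t^2$ and $\eta_d\le1/n$.

\begin{lemma}
\label{lem:subadditive}
For subadditive valuations and the parameters (\ref{eqn:params}), there is a bidding rule that runs in polynomial time and makes $O(\log n)$ demand and value queries.
\end{lemma}

\begin{proof}
Write $f=f_i$ and $c=c_i(\pi)\le2n$, and define
\[
U(\rho)=\max_{S\subseteq\Sm}\bigl(f(S)-\pi(S)/\rho\bigr).
\]
One demand query and one value query evaluate $U(\rho)$. We have $U(\rho)\ge T-c/\rho$. Also $U(\rho)=0$ for $\rho\le1$, because $f(S)\le|S|\le\pi(S)$.

Let $\sigma$ be the smallest power of two with $U(\sigma)\ge dv$. Then $T-2c/\sigma\le U(\sigma/2)<dv$, so that
\begin{equation}
\label{eqn:sigma}
\sigma<\frac{c}{48v}.
\end{equation}
Put $\rho_t=2\eta_t\sigma$ for $0\le t\le d$. Then $\rho_0=\sigma$, $\rho_{t+1}=\eta_t\rho_t$, and $\rho_d\le2\sigma/n<1$. Since $U(\rho_0)\ge dv$ and $U(\rho_d)=0$, some $t<d$ satisfies
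\[
U(\rho_t)-U(\rho_{t+1})\ge v .
\]
Let $D$ be a set attaining $U(\rho_t)$; it is nonempty. For $X\subseteq D$, subadditivity and the optimality of $D$ give
\begin{equation}
\label{eqn:support}
f(X)\ \ge\ f(D)-f(D\setminus X)\ \ge\ \pi(X)/\rho_t .
\end{equation}
In particular $\pi_j\le\rho_t$ for all $j\in D$.

We now choose a nonempty $B\subseteq D$ with $\pi(B)\le3v\rho_t$ such that
\begin{equation}
\label{eqn:robust}
f(B\setminus X)\ge v\quad\text{whenever $X\subseteq B$ and $\pi(X)<\eta_t\,\pi(B)$}.
\end{equation}
If $\pi(D)\le2v\rho_t$, take $B=D$. For $X$ as in (\ref{eqn:robust}) we have $\pi(X)/\rho_{t+1}<\pi(D)/\rho_t$, and hence
\[
f(D\setminus X)\ \ge\ f(D)-f(X)\ \ge\ \Bigl(U(\rho_t)+\frac{\pi(D)}{\rho_t}\Bigr)-\Bigl(U(\rho_{t+1})+\frac{\pi(X)}{\rho_{t+1}}\Bigr)\ \ge\ v .
\]
Otherwise, let $B$ be a minimal subset of $D$ with $\pi(B)\ge2v\rho_t$, so that $\pi(B)\le(2v+1)\rho_t\le3v\rho_t$. In this case (\ref{eqn:robust}) follows from (\ref{eqn:support}) applied to $B\setminus X$, because $\eta_t\le1/2$.

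The rule bids for $B$ in tier $t$, with $b_j=\kappa_t\pi_j$ and $h=2\pi(B)$. The inequality $b(X)<h$ is the same as $\pi(X)<\eta_t\pi(B)$, so (B1) is (\ref{eqn:robust}). Condition (B2) holds since $\kappa_t\ge4$. Condition (B3) reads $(2\kappa_t-1)\pi(B)\le2\kappa_t\pi(B)$. By (\ref{eqn:sigma}), the stake is
\[
\kappa_th=\frac{4\pi(B)}{\eta_t}\le\frac{12v\rho_t}{\eta_t}=24v\sigma<\frac c2 .
\qedhere
\]
\end{proof}

With this rule the auction may give an item to as many as $d$ children. The following lemma removes the sharing. Both the lemma and its proof are due to Feige \cite{Feige25}; we include the argument for completeness.

\begin{lemma}[Feige \cite{Feige25}]
\label{lem:feige}
Let $d$ be a power of two, and let $A_i$ be sets of small items such that every item lies in at most $d$ of them. Then there are disjoint sets $A_i'\subseteq A_i$ with $f_i(A_i')+1\ge(f_i(A_i)+1)/d$.
\end{lemma}

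\begin{proof}
Consider the game in which a child with valuation $f$ and an opponent alternately take items from a set $A$ of small items. If the child moves first, it can secure value $f(A)/2$. Suppose not. The game is finite, so the opponent has a strategy that keeps the child below $f(A)/2$. By subadditivity, this strategy collects a set of $f$-value more than $f(A)/2$. The child can make an arbitrary first move and then follow the same strategy, taking an arbitrary item whenever the strategy asks for one that it already has. By monotonicity it gets more than $f(A)/2$, a contradiction.

If the opponent moves first and takes $j$, the child can therefore secure $f(A\setminus\{j\})/2\ge(f(A)-1)/2$. These guarantees persist when the opponent may pass, since the child can treat a pass as an arbitrary move.

The case $d=1$ is trivial, so let $d=2$. The children pick items from their own sets, one at a time, in the following order. If the item just picked also lies in the set of another child, and that set still has an unpicked item, then that child picks next. Otherwise any child whose set has an unpicked item picks next. Each child $i$ thus plays the above game on $A_i$ against an opponent who may pass, and secures $(f_i(A_i)-1)/2$, as required.

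For larger $d$, replace each item by $d/2$ copies, and distribute the children who have the item among the copies, at most two per copy. The case $d=2$ then leaves every item in at most $d/2$ sets, and reduces each $f_i(A_i)+1$ by a factor of at most $2$. Induction completes the proof.
\end{proof}

\begin{theorem}
\label{thm:subadditive}
Let $T=2d(d+96)=O((\log\log n)^2)$. If $\LP(T)$ is feasible for a separated instance with subadditive valuations, then some allocation gives every child value at least $1$. Furthermore, for restricted instances with subadditive valuations:
\begin{enumerate}
\item the configuration LP has integrality gap at most $T$;
\item a deterministic polynomial-time algorithm with value and demand queries computes a number $\lambda$ with $\lambda\le\OPT\le2T\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
Run the auction with the rule of Lemma~\ref{lem:subadditive}. If it succeeds, the children in $I$ receive big items, and Lemma~\ref{lem:feige} gives each other child value at least $(2d+1)/d-1>1$. By Theorem~\ref{thm:auction}, it succeeds whenever $\LP(T)$ is feasible. This proves the first statement. Part (1) follows by dividing the valuations by $T^*/T$.

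For part (2), compute $\beta$ as in (\ref{eqn:range}), and output $0$ if $\beta=0$. Otherwise, for each $\tau=2^k\beta\le n\beta$, $k=0,1,\ldots$, run the auction with the valuations divided by $\tau/T$. Each run takes polynomial time, since the prices are integers bounded by $2\Lambda$. Let $\lambda$ be the largest $\tau/T$ for which the auction succeeds. Then $\OPT\ge\lambda$. Some $\tau$ lies in $[T^*/2,T^*]$, so $\lambda\ge T^*/(2T)\ge\OPT/(2T)$.
\end{proof}

\smallskip \noindent \textbf{Remark.}
We do not know whether Theorem~\ref{thm:subadditive} holds with a constant $T$. Its first statement would then give constant-factor maximin-share allocations for subadditive valuations. That is an open problem (see \cite{MNPSSS}), for which a factor $O(\log\log m)$ is known \cite{SS,Feige25}. To see the implication, scale each child's valuation so that it has a partition of the items into $m$ parts of value at least $T$. As long as some remaining child values a remaining item at $1$ or more, give it that item and remove both. If $m'$ children remain, then all remaining items are small for them, and each of them has at least $m'$ intact parts. Weight $1/m'$ on $m'$ of these parts per child is a solution of $\LP(T)$.

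\end{document}
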